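# Borel Anosov groups that are neither virtually free nor virtually surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sambarino asked whether every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually free or virtually a surface group. We show that the answer is no. For every sufficiently large $d\equiv0,\pm1\pmod 8$ we construct a Borel Anosov subgroup isomorphic to the free product of a closed surface group with $\mathbb Z$. Together with a theorem of Dey, this settles the question in all sufficiently large dimensions.

## 1. Introduction

A representation $\rho:\Gamma\to\mathrm{SL}(d,\mathbb R)$ of a finitely generated group is *Borel Anosov* if its singular values satisfy
$$\log\frac{\sigma_p}{\sigma_{p+1}}(\rho(\gamma))\ge c|\gamma|-C\qquad(\gamma\in\Gamma,\ 1\le p<d)$$
for some $c>0$. A central problem is to decide which groups admit such representations.

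**Question** (Sambarino; see [CT, §7]). Is every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ virtually free or virtually a closed surface group?

**Previous results.** The answer is yes in the following cases:

- $d=3,4$, by Canary–Tsouvalas [CT];
- $d\equiv2\pmod4$, by Tsouvalas [Ts];
- $d\not\equiv0,\pm1\pmod8$, by Dey [De], where the case $d=5$ rests on a computer check.

In the remaining dimensions, Evans and Riestenberg [ER] found transverse spheres of dimension at least two in the flag manifold. These are not known to be limit sets. Even for surface groups, examples are scarce: the first non-Hitchin ones in even dimensions were found only recently, by Yao and Zhang [YZ].

**New results.**

**Theorem A.** *There is $d_0$ such that, for every $d\ge d_0$ with $d\equiv0,\pm1\pmod8$, the group $\mathrm{SL}(d,\mathbb R)$ contains a Zariski dense Borel Anosov subgroup isomorphic to $\pi_1(S)*\mathbb Z$, for some closed hyperbolic surface $S$.*

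This group contains a surface group and has infinitely many ends, so it is a counterexample. Thus, for $d\ge d_0$, Sambarino's question has a positive answer exactly when $d\not\equiv0,\pm1\pmod8$. We do not estimate $d_0$, and small dimensions such as $7,8,9$ remain open.

Dey [De] observed that a counterexample would follow from a surface group whose limit curve is not maximally transverse. We construct one.

**Theorem B.** *For the same $d$, some closed surface group has a Borel Anosov representation into $\mathrm{SL}(d,\mathbb R)$ whose whole limit curve is transverse to one fixed full flag.*

**Method.** Our starting point is the work of Zhu and Zimmer [ZZ, §§12, 14] on ping-pong and semisimplification. Ping-pong needs a flag transverse to the limit set. For hyperbolic groups, the Anosov property depends only on the semisimplification, but the limit set does not, as Barbot's examples [Ba] show. We use this freedom to create the transverse flag.

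First we need suitable semisimple pieces. In §3 we take a *curved* connection on a rank two bundle, tensor it with a large symmetric power, and make it flat by adding a rapidly oscillating term. The square of this term cancels the curvature, in the spirit of Nash's corrugations [Na], while transport along geodesics barely sees it. The term is a sum of peak sections over a net, as in Donaldson [Do]. A different second-order effect underlies [YZ].

In §4 this yields many representations whose direct sum is Borel Anosov. In §5 we show that unipotent extensions move the limit curve almost freely. In §6 we find the motion that is needed, and §7 proves the theorems.

## 2. Conventions and quoted results

Let $G=\mathrm{PSL}(2,\mathbb R)$ and $\mathbb H^2=G/K$, with curvature $-1$ and base point $o$. Put
$$X_1=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad X_2=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad J=\tfrac12\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad k_\theta=e^{\theta J}.$$
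Then $[X_1,X_2]=-J$. We identify $\theta\in\mathbb R/2\pi\mathbb Z$ with the endpoint of the ray $k_\theta e^{tX_1}o$, and write $v_\theta$ for its initial vector. A *surface group* is a torsion-free cocompact lattice $\Gamma<G$. Matrix norms are operator norms unless stated otherwise.

**(F1) Anosov representations** [La, GW, KLP, BPS]. Let $\rho:\Gamma\to\mathrm{SL}(V)$ be Borel Anosov, with $\dim V=d$ and limit map $\xi$. Choose continuous equivariant norms $|\cdot|_x$ on $V$, for $x\in\mathbb H^2$. For a unit vector $v$ with geodesic $v(t)$, the lines
$$L_p(v)=\xi^p(v^+)\cap\xi^{d-p+1}(v^-)$$
form a continuous, equivariant, flow-invariant splitting. The rates $\lambda_p(v,t)=\log(|e|_{v(0)}/|e|_{v(t)})$, for $e\in L_p(v)$, satisfy $\lambda_p-\lambda_{p+1}\ge ct-C$ for $t\ge0$. Conversely, such a splitting makes $\rho$ Borel Anosov, with $\xi^p(v^+)=L_1\oplus\dots\oplus L_p$.

If $v(0)$ and $v(t)$ are within bounded distance of $o$ and $\gamma o$, then $\lambda_p(v,t)=\log\sigma_p(\rho(\gamma))+O(1)$. If $\gamma_n\to x$ and $\gamma_n^{-1}\to y$, the flags of singular directions of $\rho(\gamma_n)$ tend to $\xi(x)$. Moreover $\rho(\gamma_n)\to\xi(x)$ locally uniformly on flags transverse to $\xi(y)$. Being Borel Anosov is open, and $\xi$ varies continuously with $\rho$.

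**(F2) Heat kernels** [tER]. Consider $G$ with the left-invariant fields $X_1,X_2$, or $\mathrm{SU}(2)$ with $iX_1,iX_2$. The heat semigroup of the sum of squares is right convolution with smooth probability densities $p_t$. Integrating the Gaussian bounds gives
$$\int\big(p_t+t^{1/2}|\widetilde X_jp_t|\big)(h)\,e^{|h|}\,dh\le C\qquad(0<t\le1).$$
Here $\widetilde X_j$ are the corresponding right-invariant fields, and $|h|$ is the sub-Riemannian distance to the identity.

**(F3) Random signs** [Tr]. Let $B_k$ be complex $n\times n$ matrices and $s_k$ independent uniform signs. With $\sigma^2=\max(\|\sum B_kB_k^*\|,\|\sum B_k^*B_k\|)$,
$$\mathbb P\big(\|\textstyle\sum s_kB_k\|\ge t\big)\le2ne^{-t^2/2\sigma^2}.$$

**(F4) Commutators** [Go]. The commutator map $\mathrm{SL}(V)^2\to\mathrm{SL}(V)$ is a submersion at any pair that commutes only with scalar matrices.

**(F5) Combination** [DK, Theorem A]. Let $\Gamma_A,\Gamma_B$ be Borel Anosov subgroups. Let $A,B$ be mutually transverse compact sets of full flags with nonempty interiors. Suppose that nontrivial elements of $\Gamma_A$ map $B$ into $\operatorname{int}A$, and nontrivial elements of $\Gamma_B$ map $A$ into $\operatorname{int}B$. Then $\langle\Gamma_A,\Gamma_B\rangle$ is Borel Anosov and isomorphic to $\Gamma_A*\Gamma_B$.

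## 3. Flattening a curved connection

### 3.1. Statement

Let $m$ be even, $P=\mathrm{Sym}^{m-1}\mathbb R^2$, and $V=P\otimes\mathbb R^2$. Let $\tau$ be the representation of $G$ on $V$. We use inner products making $X_1,X_2$ symmetric and $J$ skew. Then $P$ has an orthonormal basis $x_1,\dots,x_m$ with
$$X_1x_j=\big(\tfrac{m+1}2-j\big)x_j,\qquad Jx_j=b_jx_{j+1}-b_{j-1}x_{j-1},\qquad b_j=\tfrac12\sqrt{j(m-j)}.$$
This basis divides an endomorphism of $V$ into $2\times2$ *blocks*.

The product of the two invariant symplectic forms is a symmetric form on $V$. Its Lie algebra $\mathfrak{so}(V)$ has no nonzero $G$-invariant vector, because $V$ is a sum of two non-isomorphic irreducible representations.

We write $\operatorname{End}V$-valued forms on $\mathbb H^2$ in the moving frame. A $1$-form is a pair of functions on $G$, namely $\omega_j(g)=\tau(g)^{-1}\omega(gX_j)\tau(g)$. A $2$-form is a single $K$-equivariant function. Then
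$$d\omega=D_1\omega_2-D_2\omega_1,\qquad D_j=X_j+\operatorname{ad}\tau(X_j),$$
where the first $X_j$ acts as a left-invariant vector field. The curvature of $d+\omega$ is $d\omega+[\omega_1,\omega_2]$.

For $R\ge1$, choose a surface group $\Gamma$ with injectivity radius at least $1$ and $d(o,\gamma o)\ge2R+3$ for all $\gamma\ne1$. Such groups exist by residual finiteness. Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
$$\chi(x)=\chi_0(d(x,\Gamma o)-R),\qquad Y=\{x:d(x,\Gamma o)\ge R+1\},\qquad w(x)=e^{-c_0d(x,Y)}.$$
The absolute constant $c_0\in(0,\frac12]$ is chosen below. Write $\|f\|_w=\sup\|f\|/w$. All estimates in this section are uniform in $(R,\Gamma)$.

**Theorem 3.1.** *Let $\kappa>0$. If $m$ is large enough and $0<\delta\le(\log m)^{-10}$, then for every $(R,\Gamma)$ there is a smooth $\Gamma$-invariant flat $\mathfrak{so}(V)$-connection $d+\beta+\eta+\zeta$ such that*
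$$\beta_j=-\delta\chi\cdot1\otimes X_j,\qquad\|\eta\|_w\le1,\qquad\|\zeta\|_w\le\kappa\delta,$$
*and every block of $\eta_1$ has norm at most $m^{-1/10}w$.*

### 3.2. A right inverse of $d$

The group $\mathrm{SU}(2)$ acts on $\operatorname{End}P_{\mathbb C}$ and $\operatorname{End}V_{\mathbb C}$ by unitary conjugation. *Spin $l$* refers to its irreducible representation of dimension $2l+1$. The space $\operatorname{End}P_{\mathbb C}$ contains each spin $0,\dots,m-1$ once. Let $\Pi^L$ be its projection onto spins $\le L$. We also let $\Pi^L$ act on the first factor of $\operatorname{End}V=\operatorname{End}P\otimes\operatorname{End}\mathbb R^2$.

**Lemma 3.2.** *There is a $G$-equivariant linear operator $\mathcal R$ from bounded continuous $2$-forms to continuous $1$-forms with the following properties, where $C$ is absolute.*

*(a) $\|\mathcal Rf\|_w\le C\|f\|_w$. If $f$ takes values in $\mathfrak{so}(V)$, then so does $\mathcal Rf$, and $d\mathcal Rf=f$.*

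*(b) If $f$ involves only spins $\ge n\ge1$, then $\|\mathcal Rf\|_w\le Cn^{-1/4}\|f\|_w$.*

*(c) Consider a sequence of forms $f$, with $m,R,\Gamma$ varying, such that $\|f\|_{w^2}$ is bounded and*
$$\sup_g\Big\|\int_G\psi(h)\,\Pi^Lf(gh)\,dh\Big\|\to0\quad\text{for all }L\text{ and all }\psi\in C_c(G).$$
*Then $\|\mathcal Rf\|_w\to0$.*

*Proof.* Put $D_j^*=-X_j+\operatorname{ad}\tau(X_j)$ and $\Lambda=\sum_j(\operatorname{ad}\tau(X_j))^2$. Then
$$D_1D_1^*+D_2D_2^*=-(X_1^2+X_2^2)+\Lambda,$$
and the two terms on the right commute. Let $\mathcal P_t=e^{t(X_1^2+X_2^2)}$. Let $\mathcal Q_t$ be $e^{-t\Lambda}$ composed with the projection that removes spin $0$. Define
$$s=\int_0^\infty\mathcal P_t\mathcal Q_tf\,dt,\qquad\mathcal Rf=(-D_2^*s,\ D_1^*s).$$

By (F2) and Jensen's inequality, we can choose $c_0$ so that $\mathcal P_t$ has norm at most $Ce^{t/2}$ for both $\|\cdot\|_w$ and $\|\cdot\|_{w^2}$.

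The operator $e^{-t\Lambda}$ averages conjugations against the heat kernel of $\mathrm{SU}(2)$, so it is a contraction. On spin $l$ and $J$-weight $a$ we have $\Lambda=l(l+1)-a^2\ge l$. The projection onto this subspace is integration against $2l+1$ times a matrix coefficient, so it has norm at most $2l+1$. Hence on spins $\ge n$,
$$\|\mathcal Q_t\|\le\vartheta_n(t):=\min\Big(2,\sum_{l\ge n}(2l+1)^2e^{-tl}\Big).$$
On the whole space, $\|\mathcal Q_t\|\le\vartheta_1(t)\le Ce^{-t}$.

Applying the derivative bounds in (F2) for time $\min(t/2,1)$ gives
$$\|\mathcal Rf\|_w\le C\int_0^\infty(1+t^{-1/2})\,\|\mathcal P_t\mathcal Q_tf\|_w\,dt.\tag{3.1}$$
This proves the bound in (a). The identity $d\mathcal Rf=f$ holds in distributions because $\mathfrak{so}(V)$ has no spin $0$ part. Splitting (3.1) at $t=n^{-1/2}$ proves (b).

For (c), fix $t$. The form $(1-\Pi^L)f$ involves only spins $\ge L$. So $\|\mathcal Q_t(1-\Pi^L)f\|_\infty\le CL^3\vartheta_L(t)$, which tends to $0$ as $L\to\infty$. For fixed $L$ we have $\|\mathcal P_t\Pi^Lf\|_\infty\to0$, since $C_c(G)$ is dense in $L^1(G)$. Thus $\|\mathcal P_t\mathcal Q_tf\|_\infty\to0$. Now use $\|\cdot\|_w^2\le\|\cdot\|_\infty\|\cdot\|_{w^2}$ and dominated convergence in (3.1). ∎

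### 3.3. The oscillating matrices

Fix $0<\varepsilon<\frac14$. In §§3.3–3.4 constants may depend on $\varepsilon$, except that $C_L$ depends only on $L$. Put $n=\lfloor m^{1/8}\rfloor$ and $M=2n^2$. For $0\le q<n$, let
$$\mathcal K_q=\{k\in[\varepsilon m,(1-\varepsilon)m]:k\equiv2qn\bmod M\}.$$
These sets are disjoint and consist of multiples of $2n$.

Let $E=X_1-iX_2$, acting on $P_{\mathbb C}$. Put
$$T_k=E^k/\|E^k\|_{\mathrm{HS}},\qquad\Theta_k=\tfrac M2(T_k^*T_k+T_kT_k^*).$$
Then $\overline{T_k}=T_k^*$, and $T_k$ is a highest weight vector of spin $k$ and $J$-weight $k$.

Index an orthonormal $J$-eigenbasis by $r=0,\dots,m-1$, so that $E$ raises $r$ by one with coefficient $\sqrt{(r+1)(m-1-r)}$. Let $I_\varepsilon$ be the projection onto the basis vectors with $\varepsilon/2\le|r/m-\frac12|\le(1-\varepsilon)/2$.

**Lemma 3.3.** *The following hold uniformly in $q$ as $m\to\infty$, with sums over $k\in\mathcal K_q$.*

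*(a) $\|\sum\Theta_k\|\le C$. For each $L$,*
$$\sum\|\Pi^L\Theta_k\|\le C_L,\qquad\Pi^L\Big(\sum\Theta_k-I_\varepsilon\Big)\to0,\qquad\|\Pi^L(1-I_\varepsilon)\|\le C_L(\varepsilon+m^{-1}).$$

*(b) There are signs $s_k$ such that, for all $|z|\le1$, the matrix*
$$A_q(z)=\sum s_k\sqrt{\frac{M(2k+1)}{4\pi m}}\;z^{k+1}T_k$$
*has norm at most $\log m$, and its entries in the basis $(x_j)$ have modulus at most $m^{-1/9}$.*

*Proof.* (a) The matrix $T_k^*T_k$ is diagonal in the $J$-eigenbasis. Its entries $\pi_k(r)$ form a probability distribution, symmetric about $r_k=(m-1-k)/2$, with
$$\frac{\pi_k(r+1)}{\pi_k(r)}=1-\frac{k\,(2(r-r_k)+1)}{(r+1)(m-1-r)}.$$
So $\pi_k$ decays from its maximum at a Gaussian rate, and is comparable to its maximum when $|r-r_k|\le\sqrt m$. Hence
$$\pi_k(r)\le Cm^{-1/2}e^{-c(r-r_k)^2/m}.$$
The entries of $T_kT_k^*$ are the same, shifted by $k$. The centres are spaced by $M/2\le\sqrt m$. Therefore $\sum\Theta_k$ is bounded, and as a density in the variable $r/m$ it has the same weak limit as $I_\varepsilon$.

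On diagonal matrices, $\Pi^L$ is the orthogonal projection onto polynomials of degree $\le L$ in $r/m$. It is determined by the first $L+1$ moments, through a Gram matrix that converges to an invertible one. Since $\Theta_k\ge0$ has trace $M$, the remaining assertions follow.

(b) A unit highest weight vector of spin $k$ is the $2k$-th tensor power of $(1,-i)/\sqrt2$. So the components of $T_k$ in the eigenspaces of $\operatorname{ad}X_1$ have squared Hilbert–Schmidt norms $4^{-k}\binom{2k}{k+l}\le k^{-1/2}$. For different $k$ these components are orthogonal. Each matrix unit of the basis $(x_j)$ lies in one eigenspace. Bessel's inequality gives
$$M\sum|\langle T_kx_j,x_{j'}\rangle|^2\le M(\varepsilon m)^{-1/2}\le Cm^{-1/4}.$$

Choose the signs at random. For fixed $z$, (F3) applies to $A_q(z)$ with $\sigma^2\le C$ by (a), and to each entry with $\sigma^2\le Cm^{-1/4}$. Thus half of each desired bound is exceeded with probability smaller than every power of $m$. Take a union bound over the entries and over an $m^{-4}$-net of the disc. This suffices because $\|A_q'(z)\|\le m^3$. ∎

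### 3.4. Proof of Theorem 3.1

Direct computation gives
$$d\beta=\delta\cdot1\otimes\Omega,\qquad\Omega=-(X_1\chi)X_2+(X_2\chi)X_1+2\chi J.$$
The function $\Omega$ is uniformly bounded and Lipschitz, and is supported within distance $1$ of $Y$. By Lemmas 3.2(c) and 3.3(a), $\|\mathcal R((1-I_\varepsilon)\otimes\Omega)\|_w\to0$ along any sequence with $\varepsilon\to0$ and $m\to\infty$. So we may fix $\varepsilon$ such that, for all large $m$,
$$\|\mathcal R((1-I_\varepsilon)\otimes\Omega)\|_w\le\kappa/4.\tag{3.2}$$

**Closed peak forms.** Let $e=(1,-i)/\sqrt2$ and $z(g)=\langle ge,e\rangle^{-2}$. Then
$$(X_1-iX_2)z=0,\qquad z(gk_\theta)=e^{-i\theta}z(g),\qquad|z(g)|=\cosh^{-2}\big(\tfrac12d(o,go)\big).$$
The second identity shows that $(z^{k+1}T_k,\,-iz^{k+1}T_k)$ is a $1$-form on $\mathbb H^2$. Its differential is $-i(D_1-iD_2)(z^{k+1}T_k)$. This vanishes by the first identity and $[E,T_k]=0$.

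**Definition of $\eta$.** Lift a maximal $m^{-1/2}$-separated subset of $\Gamma\backslash\mathbb H^2$. Each of its points $y$ has a Voronoi cell $C_y$ of area $|C_y|\asymp1/m$. Choose $g_y\in G$ with $g_yo=y$, equivariantly. All further choices are made $\Gamma$-invariantly.

Attach two *labels* $\alpha$ to each $y$. Choose uniformly bounded nilpotent matrices $B'_\alpha,B''_\alpha\in\mathfrak{sl}(2,\mathbb R)$ with
$$\sum_{\alpha\text{ at }y}[B'_\alpha,B''_\alpha]=m|C_y|\,\Omega(g_y),$$
taking them zero if $\Omega(g_y)=0$. To do this, write the right side $Z$ as $(Z+10\|Z\|X_1)-10\|Z\|X_1$. Each summand is conjugate, by a bounded matrix, to a positive multiple of $X_1$. Such a multiple is a commutator of two nilpotents.

Put $r_m=m^{-1/2}\log m$. A ball of radius $2r_m$ contains $O(\log^2m)$ labels. So we can greedily assign classes $q(\alpha)\in\{0,\dots,n-1\}$ such that distinct labels of the same class are at distance at least $2r_m$. For $\alpha$ at $y$, define
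$$\mathbf A_\alpha(g)=A_{q(\alpha)}\big(z(g_y^{-1}g)\big)\otimes\operatorname{Ad}(g^{-1}g_y)(B'_\alpha-iB''_\alpha).$$
Set
$$\mathbf A=\sum_\alpha\mathbf A_\alpha,\qquad\eta=\sqrt\delta\,(\operatorname{Re}\mathbf A,\operatorname{Im}\mathbf A).$$
The second tensor factors are flat sections, so $d\eta=0$. Since $k$ is even, $E^k$ is self-adjoint for the symplectic form of $P$. Hence $\eta$ takes values in $\mathfrak{so}(V)$.

At distance $r$ from $y$, the terms of $\mathbf A_\alpha$ have total norm at most $Cm^2e^r\cosh(r/2)^{-2\varepsilon m}$. Thus the labels at distance $\ge r_m$ from a point contribute in total $O(m^{-N}w^2)$ there, for every $N$. We call this the *tail bound*. Lemma 3.3(b) applies to the remaining $O(\log^2m)$ labels. So $\|\mathbf A\|_{w^2}\le C\log^3m$, and the blocks of $\mathbf A$ are $O(m^{-1/9}\log^2m)\,w^2$. This gives the stated bounds on $\eta$.

**The quadratic term.** Expand $[\operatorname{Re}\mathbf A,\operatorname{Im}\mathbf A]=\frac i2[\mathbf A,\overline{\mathbf A}]$ over pairs $(\alpha,k),(\alpha',k')$. Write it as $f_0+f_1+f_2$, where

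- $f_0$ contains the terms with $(\alpha,k)=(\alpha',k')$;
- $f_1$ contains those with $k=k'$ and $\alpha\ne\alpha'$;
- $f_2$ contains those with $k\ne k'$.

If $B'^2=B''^2=0$, $\overline A=A^*$, and $Z=A\otimes(B'-iB'')$, then
$$[\operatorname{Re}Z,\operatorname{Im}Z]=-\tfrac12(AA^*+A^*A)\otimes[B',B''].$$
Consequently
$$f_0(g)=-\sum_\alpha\sum_{k\in\mathcal K_{q(\alpha)}}|C_y|\,\varrho_k(d(go,y))\;\Theta_k\otimes\Omega_\alpha(g),$$
where
$$\varrho_k(r)=\frac{2k+1}{4\pi}\cosh(r/2)^{-4k-4},\qquad\Omega_\alpha(g)=\frac{\operatorname{Ad}(g^{-1}g_y)[B'_\alpha,B''_\alpha]}{m|C_y|}.$$
We have $|C_y|\varrho_k(r)\le C\cosh(r/2)^{-4\varepsilon m}$. Summing over the net and using Lemma 3.3(a) gives $\|f_0\|_{w^2}\le C$.

We claim that $f_0+I_\varepsilon\otimes\Omega$ satisfies the hypothesis of Lemma 3.2(c) as $m\to\infty$. Each $\varrho_k(d(\cdot,y))$ is a probability density on $\mathbb H^2$, and it concentrates at $y$ uniformly in $k$. The $\Omega_\alpha$ are uniformly Lipschitz at bounded distance from $g_yK$. Also $\sum_k\|\Pi^L\Theta_k\|\le C_L$. So in $\int\psi(h)\Pi^Lf_0(gh)\,dh$ we may replace $|C_y|\varrho_k$ by the indicator of $C_y$, with error $o(1)$ uniformly in $g$. By Lemma 3.3(a) we may then replace $\sum_k\Theta_k$ by $I_\varepsilon$. Finally, the two functions $\Omega_\alpha$ at $y$ add up to $\Omega$ on $g_yK$, and hence to $\Omega+o(1)$ over $C_y$. This proves the claim, so
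$$\|\mathcal R(f_0+I_\varepsilon\otimes\Omega)\|_w\to0.\tag{3.3}$$

In $f_1$ the two labels have the same class, so one of them is at distance at least $r_m$. The tail bound gives $\|f_1\|_w\to0$. By subtraction, $\|f_2\|_w\le C\log^6m$. The first tensor factors in $f_2$ have $J$-weight $k-k'$, with $|k-k'|\ge2n$. So $f_2$ involves only spins $\ge n$, and Lemma 3.2(b) gives $\|\mathcal Rf_2\|_w\to0$.

**Correction.** The curvature $f$ of $d+\beta+\eta$ takes values in $\mathfrak{so}(V)$, and
$$f=\delta(1\otimes\Omega+f_0+f_1+f_2)+O(\delta^{3/2}\log^3m)\,w.$$
By (3.2), (3.3) and the last paragraph, $\|\mathcal Rf\|_w\le\kappa\delta/2$ for large $m$. Also $\|\beta+\eta\|_\infty\to0$. Therefore
$$\zeta\longmapsto-\mathcal R\big(f+[\beta_1+\eta_1,\zeta_2]+[\zeta_1,\beta_2+\eta_2]+[\zeta_1,\zeta_2]\big)$$
is a contraction of the ball $\|\zeta\|_w\le\kappa\delta$ in the space of continuous $\Gamma$-invariant $\mathfrak{so}(V)$-valued forms. Its fixed point makes $d+\beta+\eta+\zeta$ flat. The fixed point is smooth by bootstrapping, because $\sum D_jD_j^*$ is elliptic on sections over $\mathbb H^2$. ∎

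## 4. The building blocks

Order the basis of $V$ as $x_1\otimes e_+,\ x_1\otimes e_-,\ x_2\otimes e_+,\dots$, where $e_\pm$ is the standard basis of $\mathbb R^2$. Then $\tau(X_1)+\beta_1$ is diagonal. Its entries are the *weights*
$$\mu_{2j-1}=\tfrac m2-j+1-\tfrac12\delta\chi,\qquad\mu_{2j}=\tfrac m2-j+\tfrac12\delta\chi.\tag{4.1}$$
The gap $\mu_p-\mu_{p+1}$ equals $1-\delta\chi$ for odd $p$, and $\delta\chi$ for even $p$.

Identify $V$ with $P_{\mathbb C}$ by $e_+\mapsto1$, $e_-\mapsto i$. Then $K$ acts complex linearly. There is a basis of complex functionals $\varphi_\nu$, indexed by the integers $1-\frac m2\le\nu\le\frac m2$, with $\varphi_\nu\circ\tau(k_\theta)=e^{i\nu\theta}\varphi_\nu$. Call an enumeration $\nu_1,\dots,\nu_m$ of these integers *balanced* if
$$\Big|\sum_{l\le j}(\nu_l-\tfrac12)\Big|\le9\min(j,m-j)\quad\text{for all }j.$$
Given one, put $F_j=\bigcap_{l\le j}\ker\varphi_{\nu_l}$. This subspace has real codimension $2j$.

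**Proposition 4.1.** *Let $m$ be large and even, and let $(\log m)^{-12}\le\delta\le(\log m)^{-10}$. For every $(R,\Gamma)$ there is a Borel Anosov representation $\rho:\Gamma\to\mathrm{SL}(V)$ with the following properties.*

*(a) With integrals taken along the geodesic $[o,\gamma o]$,*
$$\Big|\log\sigma_p(\rho(\gamma))-\int\mu_p\Big|\le\frac\delta{100}\int\chi+1.$$

*(b) Fix $m$, $\delta$ and a balanced enumeration. For large $R$, we have $\xi^{2j}(\theta)\oplus F_j=V$ for all $j,\theta$. There are identifications $F_{j-1}/F_j\cong\mathbb C$ under which the image of $\xi^{2j-1}(\theta)\cap F_{j-1}$ tends to $\mathbb Re^{i\nu_j\theta}$ as $R\to\infty$, uniformly in $\theta$.*

*Proof.* Let $\rho$ be the holonomy of the connection in Theorem 3.1, with $\kappa$ a small absolute constant.

**Geodesics.** Suppose a geodesic crosses a ball $B(\gamma o,R+1)$ during the time $[-T,T]$. Its distance $r(t)$ to the centre satisfies $\cosh r(t)=\cosh r(0)\cosh t$. Hence $R+1-r(t)\ge T-|t|-\log2$, and the crossing contributes $O(1)$ to $\int w$. Between crossings the geodesic spends time at least $1$ in $Y$. So on every segment of length $t$,
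$$\int w\le C\Big(1+\int\chi\Big),\qquad\int\chi\ge\frac t{2R+3}-1,\tag{4.2}$$
with $C$ absolute.

**Removing $\eta$.** Along $ge^{tX_1}$, flat sections satisfy
$$y'=-(\tau(X_1)+\beta_1+\eta_1+\zeta_1)y.$$
Write $\tau(X_1)+\beta_1=H+B$, where $H=X_1\otimes1$ and $\|B\|\le1$. Decompose $\eta_1=\sum_l\eta^{(l)}$ with $[H,\eta^{(l)}]=l\eta^{(l)}$. Each $\eta^{(l)}$ is a single diagonal of blocks, so $\|\eta^{(l)}\|\le m^{-1/10}w$.

For $l\ne0$, let $S_l$ be the bounded solution of $S_l'+lS_l=-\eta^{(l)}$. Since $c_0\le\frac12$, we have $\|S_l\|\le2m^{-1/10}w/|l|$. Thus $S=\sum S_l$ satisfies $\|S\|=o(\delta)\,w$ as $m\to\infty$. The substitution $y=(1+S)\tilde y$ gives
$$\tilde y'=-(\operatorname{diag}(\mu_p)+\mathcal E)\tilde y,\qquad\mathcal E=(1+S)^{-1}\big(\eta^{(0)}+[B,S]+\eta_1S+\zeta_1(1+S)\big).$$
For large $m$, we have $\|\mathcal E\|\le2\kappa\delta w$.

**Cones.** Split $\tilde y=(y_+,y_-)$ after the $p$-th coordinate. In backward time, the slope $s=|y_-|/|y_+|$ satisfies
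$$s'\le-(\mu_p-\mu_{p+1})s+4\|\mathcal E\|$$
as long as $s\le1$. So a solution with slope zero at time $T$ satisfies, for $t\le T$,
$$s(t)\le4\int_t^T\|\mathcal E(u)\|\exp\Big(-\int_t^u(\mu_p-\mu_{p+1})\Big)du\le C\kappa.\tag{4.3}$$
For even $p$, the last inequality follows from (4.2) by cutting time into intervals on which $\delta\int\chi=1$. Choose $\kappa$ with $C\kappa\le\frac1{20}$.

In this cone $|y_+|$ grows in backward time at rate at least $\mu_p-2\|\mathcal E\|$. So the propagator $\Phi_T$ from time $T$ to time $0$ satisfies $\log\sigma_p(\Phi_T)\ge\int(\mu_p-2\|\mathcal E\|)$. The same argument in forward time, for the complementary coordinates, gives $\log\sigma_{p+1}(\Phi_T)\le\int(\mu_{p+1}+2\|\mathcal E\|)$. The extreme bounds on $\sigma_1$ and $\sigma_{2m}$ are immediate.

Along $[o,\gamma o]$, the matrix $\rho(\gamma)$ equals $\Phi_T$ up to orthogonal factors and the factors $1+S$. By (4.2), we obtain (a) for small $\kappa$. Then (a), (4.1) and (4.2) show that $\rho$ is Borel Anosov.

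**The limit curve.** Let $V^p$ be the span of the first $p$ basis vectors. The map $\Phi_T$ expands $V^p$ exponentially more than $\sigma_{p+1}(\Phi_T)$. By (F1), along the ray to $\theta$,
$$\tau(k_\theta)^{-1}\xi^p(\theta)=(1+S(0))\lim_{T\to\infty}\Phi_TV^p.$$
Let $R\to\infty$. Then $w\to0$ locally uniformly. So $S(0)\to0$, and for odd $p$ the bound (4.3) at $t=0$ tends to zero.

Hence every limit of the flags $\tau(k_\theta)^{-1}\xi(\theta)$, with $\theta$ allowed to vary, has odd-dimensional members $V^{2j-1}$. Its even-dimensional members, for $j<m$, have the form
$$V^{2j-2}+\mathbb Rx_j+\mathbb R(ix_j+sx_{j+1}),\qquad|s|\le\tfrac1{20}.\tag{4.4}$$

Let $J$ now denote the action on $P_{\mathbb C}$ induced from $P$, so that $\varphi_\nu\circ J=i(\nu-\frac12)\varphi_\nu$. The space $V^{2j}$ is the complex span of $x_1,Jx_1,\dots,J^{j-1}x_1$. Since $x_1$ is cyclic, all $\varphi_\nu(x_1)$ are nonzero. The Vandermonde determinant therefore gives $V^{2j}\oplus F_j=V$.

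So $x_{j+1}\equiv\alpha_jx_j$ modulo $V^{2j-2}+F_j$, for some $\alpha_j\in\mathbb C$. Evaluate $\varphi_{\nu_1}\wedge\dots\wedge\varphi_{\nu_j}$ on
$$J(x_1\wedge\dots\wedge x_j)=b_j\,x_1\wedge\dots\wedge x_{j-1}\wedge x_{j+1}.$$
This gives $b_j\alpha_j=i\sum_{l\le j}(\nu_l-\frac12)$, so $|\alpha_j|\le18$. Thus $i+s\alpha_j$ is not real, and (4.4) is transverse to $F_j$. Since $F_j$ is $K$-invariant, compactness proves the first part of (b).

Finally, $V^{2j-1}\cap F_{j-1}$ projects to a line in $F_{j-1}/F_j$, and $k_\theta$ acts on this quotient by $e^{i\nu_j\theta}$. This proves the second part. ∎

## 5. Moving limit curves by unipotent extensions

In this section $\rho=\rho_1\oplus\dots\oplus\rho_N$ is any Borel Anosov representation of a surface group on $V=\bigoplus V_a$, with $\rho_a:\Gamma\to\mathrm{SL}(V_a)$ and $\dim V=d$.

Each line $L_p$ lies in one summand $V_a$. We call $a$ the *colour* of $p$. Each $\rho_a$ is Borel Anosov, with limit map $\xi_a$. Call indices $p<q$ *close* if, for some $c>0$,
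$$\lambda_p(v,t)-\lambda_q(v,t)\le(1-c)t+C\qquad(t\ge0).$$
This is an open condition on $\rho$, because it can be tested at a single large time on the compact unit tangent bundle.

Let $\mathfrak u=\bigoplus_{a<b}\operatorname{Hom}(V_b,V_a)$ and $U=1+\mathfrak u$. Call $Z\in\mathfrak u$ *admissible at $\theta$* if its component in $\operatorname{Hom}(L_p(v_\theta),L_q(v_\theta))$ vanishes whenever $p<q$ are not close.

**Proposition 5.1.** *Let $g:\mathbb R/2\pi\mathbb Z\to U$ be $C^1$, with $g^{-1}g'(\theta)$ admissible at every $\theta$. Then $g(\theta)\xi(\theta)$ is a uniform limit of limit maps of Borel Anosov representations of finite-index subgroups of $\Gamma$. These representations are block triangular with diagonal part $\rho$, and have the same rates $\lambda_p$ up to bounded error.*

*Proof.* Here forms are written in the flat trivialization and measured with the norms $|\cdot|_x$.

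**Two right inverses.** Let $\phi_t$ be the geodesic flow, with generator $X$. Along it, the norm on $\operatorname{Hom}(L_p,L_q)$ scales by $e^{\lambda_p-\lambda_q}$. Elements of $\mathfrak u$ have no components with $p=q$. Let $\pi_v^s$ be the projection onto the decaying components $q<p$, and $\pi_v^u$ the projection onto the growing ones. For bounded continuous $f:T^1\mathbb H^2\to\mathfrak u$, put
$$\mathcal Sf(v)=\int_{-\infty}^0\pi^s_vf(\phi_tv)\,dt-\int_0^\infty\pi^u_vf(\phi_tv)\,dt.$$
Then $X\mathcal Sf=f$. The operator $\mathcal S$ is bounded, commutes with $\Gamma$, and preserves each $\operatorname{Hom}(V_b,V_a)$. It also preserves bounded locally uniform convergence.

If $f$ is a function on $\mathbb H^2$, the vector field $\frac1{2\pi}\int_{T^1_x}\mathcal Sf(v)\,v\,dv$ has distributional divergence $f$. This follows by integrating by parts against Liouville measure. Contracting with the area form gives a bounded equivariant right inverse $\mathcal R'$ of $d$ on continuous $\mathfrak u$-valued $2$-forms. It too preserves each $\operatorname{Hom}(V_b,V_a)$.

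**Periodic flat connections.** In polar coordinates about $o$, put
$$\Psi=\exp\big(\chi_0(r-1)\log g(\theta)\big),\qquad\omega=\Psi^{-1}d\Psi.$$
The form $\omega$ is continuous and flat. For $r\ge2$ it equals $g^{-1}g'\,d\theta$. Since $|d\theta|=1/\sinh r$, admissibility gives $|\omega|=O(e^{-cr})$.

Cut $\omega$ off between the radii $n$ and $n+1$. The resulting curvature is $O(e^{-cn})$. Choose a finite-index subgroup $\Gamma_n$ under which the translates of $B(o,n+1)$ are disjoint, and sum the translates of the cut-off form.

If a bounded form has curvature $f$ with values in the power $\mathfrak u^k$, then subtracting $\mathcal R'f$ leaves curvature of size $O(\|f\|_\infty)$ with values in $\mathfrak u^{k+1}$. After $N$ such steps we obtain continuous flat $\Gamma_n$-invariant forms $\omega_n$. They are uniformly bounded and tend to $\omega$ locally uniformly.

Applying the Poincaré lemma block by block gives $C^1$ maps $\Psi_n:\mathbb H^2\to U$ with $\Psi_n^{-1}d\Psi_n=\omega_n$ and $\Psi_n(o)=1$. Put $\rho_{(n)}(\gamma)=\Psi_n(\gamma o)\rho(\gamma)$. Invariance of $\omega_n$ gives
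$$\Psi_n(\gamma x)=\rho_{(n)}(\gamma)\Psi_n(x)\rho(\gamma)^{-1}.$$
So $\rho_{(n)}$ is a representation of $\Gamma_n$, with equivariant norms $|\Psi_n(x)^{-1}\cdot|_x$.

**Limit maps.** View $\omega_n$ as a function on $T^1\mathbb H^2$. Solve $h_n=1-\mathcal S(\omega_nh_n)$ by a finite Neumann series. The maps $h_n:T^1\mathbb H^2\to U$ are equivariant and uniformly bounded, and $X(\Psi_nh_n)=0$.

The lines $\Psi_nh_nL_p$ therefore form a flow-invariant splitting for $\rho_{(n)}$, with rates $\lambda_p+O(1)$. By (F1), $\rho_{(n)}$ is Borel Anosov, with limit map $h_n(v_\theta)\xi(\theta)$.

The $h_n$ converge locally uniformly to the analogous solution $h$ for $\omega$. For $t\ge2$, the element $h(\phi_tv_\theta)$ is constant, since $\omega$ vanishes on radial vectors there. It is also bounded in the moving norms. So it has no growing component, and it fixes $\xi(\theta)$. Since $\Psi h$ is flow-invariant,
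$$h(v_\theta)\xi(\theta)=g(\theta)h(\phi_2v_\theta)\xi(\theta)=g(\theta)\xi(\theta).\qquad∎$$

Now divide $\{1,\dots,d\}$ into consecutive intervals $(d_{j-1},d_j]$, called *clusters*. Let $V=F_0\supset F_1\supset\cdots$ be subspaces, each the sum of its intersections with the $V_a$. Put $W_j=F_{j-1}/F_j$. Consider four conditions.

**(H1)** $\xi^{d_j}(\theta)\oplus F_j=V$ for all $j,\theta$. Thus $\xi(\theta)$ induces a full flag $\bar\xi_j(\theta)$ in $W_j$.

**(H2)** Indices of different colours in the same cluster are close.

**(H3)** Suppose colour $b$ occurs in cluster $j_1$, and colour $a\ne b$ occurs in cluster $j_2>j_1$. Then for some $j_1\le j<j_2$, the last index $\le d_j$ of colour $b$ is close to the first index $>d_j$ of colour $a$.

**(H4)** For each $j$ there is a smooth loop $u_j(\theta)$ of transformations of $W_j$, block unitriangular as in $U$, such that all the flags $u_j(\theta)\bar\xi_j(\theta)$ are transverse to one fixed full flag in $W_j$.

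**Proposition 5.2.** *Assume (H1)–(H4), and that $\Gamma$ has genus greater than $d^2+1$. After an arbitrarily small perturbation of the $\rho_a$, there is a representation as in Proposition 5.1 whose limit curve is transverse to a fixed full flag.*

*Proof.* All four hypotheses survive small perturbations.

**Rank one directions.** For $a<b$ and $j$ as in (H3), let
$$\mathfrak n_{abj}=\operatorname{Hom}\big(V_b/(F_j\cap V_b),\,F_j\cap V_a\big).$$
By (H3), these spaces span $\mathfrak n=\{Z\in\mathfrak u:ZF_{j-1}\subset F_j\text{ for all }j\}$.

Let $k$ and $l$ be the numbers of indices $\le d_j$ of colours $a$ and $b$. By (H1),
$$\ell_{abj}(\theta)=\big(\xi_a^{k+1}(\theta)\cap F_j\big)\otimes\big(\xi_b^{l-1}(\theta)+(F_j\cap V_b)\big)^\perp$$
is a line in $\mathfrak n_{abj}$ that depends continuously on $\theta$. Here $\perp$ denotes the annihilator in $V_b^*$. Elements of this line kill $\xi_b^{l-1}(\theta)$ and have image in $\xi_a^{k+1}(\theta)$. By (H3), they are admissible at $\theta$.

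**We may assume that the lines $\ell_{abj}(\theta)$ span $\mathfrak n_{abj}$.** Take standard generators $\alpha_1,\beta_1,\dots,\alpha_h,\beta_h$ of $\Gamma$. Fix a colour $a$, and let $A=\rho_a(\alpha_h)$ and $B=\rho_a(\beta_h)$. The group commutator $[A,B]$ has distinct real eigenvalues. In its eigenbasis, form the graph that joins two indices when $A$ or $B$ has a nonzero entry between them.

If the graph is disconnected, then $A$ and $B$ preserve a coordinate splitting $V_a=V'\oplus V''$. For $Z_1,Z_2\in\operatorname{Hom}(V'',V')$,
$$[(1+Z_1)A,(1+Z_2)B]=(1+Z_3)[A,B],$$
where $Z_3\in\operatorname{Hom}(V'',V')$ depends linearly on $(Z_1,Z_2)$. By counting dimensions, some arbitrarily small nonzero pair gives $Z_3=0$. This perturbation preserves the surface relation and joins two components of the graph.

After finitely many steps the graph is connected, so only scalars commute with both $A$ and $B$. By (F4), we can now perturb $\rho_a(\alpha_1),\dots,\rho_a(\alpha_{h-1})$ freely. So the flags $\xi_a(\alpha_t^+)$, for all colours $a$ and all $t<h$, can be moved independently in open sets.

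The lines $\ell_{abj}(\alpha_t^+)$ span $\mathfrak n_{abj}$ for a Zariski open set of such flags. This set is nonempty, because every rank one line arises from suitable flags and $h-1\ge\dim\mathfrak n_{abj}$. A generic small perturbation therefore has the required property.

**Closing the loop.** By (H1), $V=\bigoplus_j(\xi^{d_j}(\theta)\cap F_{j-1})$, and the $j$-th summand is identified with $W_j$. Let $Z_0(\theta)\in\mathfrak u$ act on it by $u_j^{-1}u_j'(\theta)$. By (H2), $Z_0(\theta)$ is admissible.

Let $Z(\theta)$ be a sum of continuous sections of the lines $\ell_{abj}(\theta)$, supported in $(0,2\pi)$. Solve
$$g'=g\,(Z_0+Z),$$
where $g(0)\in U$ preserves every $F_j$ and induces $u_j(0)$ on $W_j$. Then $g(\theta)$ preserves every $F_j$ and induces $u_j(\theta)$ on $W_j$. In particular, $g(0)^{-1}g(2\pi)-1\in\mathfrak n$.

The $(a,b)$ block of this element equals $\int_0^{2\pi}Z_{ab}$, plus terms involving only $Z_0$ and blocks $Z_{a'b'}$ with $b'-a'<b-a$. Using bump functions and the spanning property, we can make $\int Z_{ab}$ any element of $\mathfrak n\cap\operatorname{Hom}(V_b,V_a)$. By induction on $b-a$, choose $Z$ so that $g(2\pi)=g(0)$.

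Refine $(F_j)$ to a full flag using the flags in (H4). This flag is transverse to $g(\theta)\xi(\theta)$ for every $\theta$. Since transversality is open, Proposition 5.1 finishes the proof. ∎

## 6. Cancelling rotations

We now solve the linear algebra problem behind (H4). Let $W=\bigoplus_a\mathbb C_a$, with one copy of $\mathbb C$ for each colour. Give each colour an integer *frequency* $\nu_a$, and put
$$a^+=e^{i\nu_a\theta}\in\mathbb C_a,\qquad a^-=ie^{i\nu_a\theta}\in\mathbb C_a.$$
A *word* is an ordering $v_1,v_2,\dots$ of these vectors. It defines a loop of full flags in the real vector space $W$.

Call a word *solvable* if there are a smooth block unitriangular loop $u(\theta)$ and constant real functionals $\varphi_1,\varphi_2,\dots$ such that no leading principal minor of $(\varphi_p(uv_q))$ ever vanishes. This is (H4) for that loop of flags. Note that $u$ may add to each $v_q$ any vector of lower colours.

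**Lemma 6.1.** *Partition the colours into chains. For every chain $a_0<\dots<a_r$, suppose that $\pm\nu_{a_0}\pm\dots\pm\nu_{a_r}=0$ for some signs, and that both vectors of colour $a_0$ come after the other vectors of that chain. Then the word is solvable.*

*Distinguish one chain. The word remains solvable after any disjoint exchanges of the following kind: a vector $x$ outside the distinguished chain is exchanged with a later vector $y$, of higher colour, in the distinguished chain.*

*Proof.* For the first assertion, chains can be treated separately, since the matrix will be block diagonal by chains. For $l\ge1$, define $T_l:\mathbb C_{a_l}\to\mathbb C_{a_{l-1}}$ by $T_lx=e^{-i\nu_{a_l}\theta}x$, or by the complex conjugate of this expression. Put $ux=x+T_lx$ on $\mathbb C_{a_l}$.

We have $T_la_l^+=1$ and $T_la_l^-=\pm i$. Assign to these two vectors the functionals $\operatorname{Re}$ and $\operatorname{Im}$ on $\mathbb C_{a_{l-1}}$. Principal minors not involving $a_0^\pm$ are triangular when ordered by $l$, so they equal $\pm1$.

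Modulo the vectors $ua_l^\pm$ with $l\ge1$, a vector $x\in\mathbb C_{a_0}$ equals $(-1)^rT_r^{-1}\cdots T_1^{-1}x\in\mathbb C_{a_r}$. Choose the conjugations according to the given relation among the frequencies. Then $a_0^+$ and $a_0^-$ reduce to the constants $\pm1$ and $\pm i$. Assign to them $\operatorname{Re}$ and $\operatorname{Im}$ on $\mathbb C_{a_r}$. The last two leading minors are again $\pm1$.

For an exchange, keep the functionals in their positions and replace $uy$ by $uy+ux$. This is allowed because $x$ has lower colour. The earlier position now carries $ux+uy$, and the later one carries $ux$. Subtracting the earlier column turns the later one into $-uy$.

Up to signs, we recover the old matrix with some extra entries. These lie in rows of the distinguished chain and columns of the other chains. So the matrix is block triangular by chains, and its leading minors change only by signs. ∎

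We write words by their colours, with $a^+$ before $a^-$ in the final word.

**Corollary 6.2.** *The following words are solvable:*

1. *$23411432$, if all frequencies are equal;*
2. *$254631136452$, if all frequencies are equal;*
3. *${\star}23411432{\star}$, with colour order $1<\star<2<3<4$, if $\nu_2=\nu_4$ and $\pm\nu_1\pm\nu_\star\pm\nu_3=0$ for some signs.*

*Proof.* Apply Lemma 6.1 with the data below. The last chain listed is the distinguished one.

| Case | Starting word | Chains | Positions exchanged |
|---|---|---|---|
| 1 | $22411433$ | $\{1,2\},\{3,4\}$ | $(2,8)$ |
| 2 | $224431136655$ | $\{1,2\},\{3,4\},\{5,6\}$ | $(2,12),(4,10)$ |
| 3 | ${\star}{\star}33114422$ | $\{1,\star,3\},\{2,4\}$ | $(2,10),(4,8)$ |

The lemma allows the two vectors of a colour to appear in either order in the starting word. ∎

## 7. Proofs of the theorems

### Proof of Theorem B

Write a large $d\equiv0,\pm1\pmod8$ as
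$$d=8m+12m'+e,\qquad e\in\{0,1,7\},$$
where $m$ and $m'$ are even and equal to $d/20+O(1)$. Put $\delta_0=(\log d)^{-11}$.

**The summands.** Using Proposition 4.1 with a common $(R,\Gamma)$, form two families.

- The first has four representations of dimension $2m$. Their parameters $\delta$ are $\delta_0,\dots,4\delta_0$, assigned in this order to the colours $2,3,4,1$. If $e=7$, add $\mathrm{Sym}^6\mathbb R^2$ with colour $\star$. Its weights are the constants $3,2,\dots,-3$.
- The second has six representations of dimension $2m'$. Their parameters are $5\delta_0,\dots,10\delta_0$, assigned in this order to the colours $2,5,4,6,3,1$.

If $e=1$, keep a separate trivial summand, of weight $0$.

By (4.1), all weights have the form $k+\frac12l\delta_0\chi$, with distinct integer pairs $(k,l)$ and $|l|\le10$. They are therefore totally ordered, and consecutive weights differ by at least $\frac12\delta_0\chi$. The errors in Proposition 4.1(a) are at most $\frac1{10}\delta_0\int\chi+1$.

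By (4.2), the sum of all the representations is Borel Anosov, and its rates are ordered like the weights. For the same reason, two indices are close whenever their weights differ by at most $1-\frac12\delta_0\chi$.

We now check (H1)–(H4) for each family. Call the colours other than $\star$ *ordinary*.

**Clusters.** For each $j$, put the weights $\mu_{2j-1},\mu_{2j}$ of all ordinary colours of the family into one cluster. They lie between two consecutive integers. If $\star$ is present, add its pairs of weights $\{2,1\}$, $\{0,-1\}$, $\{-2,-3\}$ to the clusters between those integers. Call these three clusters *special*. Let the weight $3$ form a cluster by itself.

Weights of different colours in one cluster differ by at most $1-\frac12\delta_0\chi$. This gives (H2). For (H3), take $j=j_1$ if $a$ is ordinary, and $j=j_2-1$ if $a=\star$. The two relevant weights are then within $5\delta_0\chi$ of the same integer, so the indices are close.

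**Frequencies.** We describe the choice for $m$; that for $m'$ is the same. Group the frequencies into pairs $\frac12\pm z$, with $z=\frac12,\frac32,\dots$. Place these pairs in increasing order of $z$, alternately from the left and right ends of the list. The $j$-th partial sum of $\nu_l-\frac12$ then has modulus at most $\min(j,m-j)+1$.

Moving the three entries $1,-1,2$ to arbitrary positions increases this bound by at most $3+\frac72$. So all enumerations obtained in this way are balanced.

If $\star$ is absent, use one such enumeration for every colour of the family.

Suppose $\star$ is present. In $\mathrm{Sym}^6\mathbb R^2$, take the successive common kernels of the $K$-eigenfunctionals of frequencies $0,1,2,3$. They have real codimensions $1,3,5,7$. The Vandermonde argument of §4 shows that they are transverse to the limit curve. The lines induced in the three quotient planes rotate with frequencies $1,2,3$. For the ordinary colours, choose enumerations that agree outside the special clusters and take the following values in them.

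| Special cluster | $\nu_\star$ | $\nu_1$ | $\nu_2=\nu_3=\nu_4$ |
|---|---|---|---|
| between $1$ and $2$ | $1$ | $2$ | $1$ |
| between $-1$ and $0$ | $2$ | $-1$ | $-1$ |
| between $-3$ and $-2$ | $3$ | $1$ | $2$ |

Each row satisfies the hypothesis of Corollary 6.2(3).

**Transversality.** For each family, let $F_j$ be the direct sum of the chosen subspaces of the appropriate codimensions in its summands. Proposition 4.1(b) gives (H1) for large $R$.

It also shows that, as $R\to\infty$, each loop $\bar\xi_j$ tends uniformly to the loop of a word in Corollary 6.2. Indeed, by (4.1), the colours in a cluster appear in increasing order of $\delta$ and then in decreasing order, with $\star$ outermost. The singleton cluster imposes no condition. Thus (H4) holds for large $R$. Fix such an $R$.

**Conclusion.** Pass to a finite-index subgroup of genus greater than $d^2+1$. Apply Proposition 5.2 to each family, using perturbations small enough that the total direct sum remains Borel Anosov. On a common finite-index subgroup we obtain two representations, each with a limit curve transverse to a fixed full flag.

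The extensions change the rates only by bounded amounts. So the direct sum of these two representations, together with the trivial summand if $e=1$, is Borel Anosov in dimension $d$.

A basis adapted to its limit flag is obtained by interleaving adapted bases of the summands in a fixed order. Interleave the functionals defining their transverse flags in the same order. Each leading principal minor is then a product of leading principal minors of the summands, so it never vanishes. This gives the required flag. ∎

### Proof of Theorem A

Let $\rho:\Gamma\to\mathrm{SL}(d,\mathbb R)$ and the flag $F$ be given by Theorem B. Choose mutually transverse compact neighbourhoods $A$ of the limit curve and $B$ of $F$. By (F1), all but finitely many elements of $\rho(\Gamma)$ map $B$ into $\operatorname{int}A$. By residual finiteness, we may pass to a finite-index subgroup in which every nontrivial element does so.

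Choose $b\in\mathrm{SL}(d,\mathbb R)$ with distinct positive eigenvalues, whose attracting and repelling flags lie in $\operatorname{int}B$. After replacing $b$ by a high power, every nontrivial power of $b$ maps $A$ into $\operatorname{int}B$. By (F5), the group $\langle\rho(\Gamma),b\rangle$ is Borel Anosov and isomorphic to $\Gamma*\mathbb Z$.

For Zariski density, fix $\gamma\ne1$ and choose $b$ generically. Then $\langle b\rangle$ is Zariski dense in a maximal torus $T$, and neither $\rho(\gamma)$ nor its inverse has a zero entry in the eigenbasis of $b$. The Lie algebra of the Zariski closure is $T$-invariant and contains both $\operatorname{Lie}T$ and $\operatorname{Ad}(\rho(\gamma))\operatorname{Lie}T$. The latter contains a matrix with all off-diagonal entries nonzero. So the Lie algebra contains every root space, and it equals $\mathfrak{sl}(d,\mathbb R)$. ∎
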